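\documentclass[twoside,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,titlesec,hyperref}
\usepackage[margin=0.85in]{geometry}
\numberwithin{equation}{section}
\titleformat{\section}[block]{\scshape\filcenter}{\thesection.}{0.5em}{}

\newcommand\R{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\cU{\mathcal{U}}
\newcommand\cV{\mathcal{V}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}

\title{\scshape\bfseries\Large gordon's theorem for continuum multidimensional schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Gordon theorem in $L^{2}(\R^{d})$ for every $d\geq2$. A Schr\"odinger operator with a bounded potential has no eigenvalues if, along a sequence of lattices whose shortest vectors tend to infinity, the potential is approximated on large balls by periodic ones with error $e^{-w}$, where $w/A^{2}\rightarrow\infty$ and $A$ is the volume of the period cell. In the plane it suffices that $w/(A\log^{2}A)\rightarrow\infty$, which is the one-dimensional condition up to logarithms. In particular, moir\'e potentials have purely continuous spectrum, at every coupling, for an explicit dense $G_{\delta}$ set of twist angles. The proof rests on a quantitative form of Thomas' theorem on the absence of flat bands.
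\end{abstract}

\section*{Introduction}

Let $d\geq2$. A bounded measurable potential $V:\R^{d}\rightarrow\R$ defines a self-adjoint Schr\"odinger operator on $L^{2}(\R^{d})$, with domain $H^{2}(\R^{d})$, by
\begin{equation}\label{gor:op}
(H_{V}\psi)(x)=-\Delta\psi(x)+V(x)\psi(x).
\end{equation}

If $V$ is periodic then $H_{V}$ has no eigenvalues, by the theorem of Thomas \cite{Th73}. We ask how well $V$ must be approximated by periodic potentials for this conclusion to survive. On the line the question was answered by Gordon \cite{Go76} (see also \cite{Si82}): it is enough that, along a sequence of periods $A\rightarrow\infty$, the error on a few periods around the origin be smaller than any exponential in $A$. Through this criterion Avron and Simon \cite{AvSi82} showed that Liouville frequencies prevent localisation, however large the coupling.

Gordon's proof applies the Cayley--Hamilton theorem to a $2\times2$ monodromy matrix, and has no direct counterpart for $d\geq2$. Gordon and Nemirovski \cite{GoNe17} obtained a criterion for discrete operators on $\Z^{d}$, where a period cell contains finitely many sites. In the continuum the Floquet operators are unbounded, the equation has solutions of arbitrarily fast exponential growth, and Thomas' argument by analytic continuation gives no rate. To our knowledge it has remained open whether Gordon's theorem, with any explicit rate, extends to $L^{2}(\R^{d})$. We show that it does.

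Let $B_{r}$ be the open ball of radius $r$ about the origin. For a lattice $\Gamma\subset\R^{d}$ of full rank, let $A=A(\Gamma)$ be the volume of a period cell and $\ell=\ell(\Gamma)$ the length of a shortest non-zero vector, so that $\ell^{d}\leq C_{d}A$. For $w\geq1$ we call $V$ \emph{$(\Gamma,w)$-approximable} if there is a real $\Gamma$-periodic function $W$ with
\begin{equation}\label{gor:approx}
\|V-W\|_{L^{2}(B_{w^{2}})}\leq e^{-w}.
\end{equation}
Truncating $W$ at the levels $\pm\|V\|_{\infty}$ preserves both periodicity and \eqref{gor:approx}, so we always take $\|W\|_{\infty}\leq\|V\|_{\infty}$.

\begin{thm}\label{gor:theorem}
Let $H_{V}$ be as in \eqref{gor:op}. Suppose that $V$ is $(\Gamma_{m},w_{m})$-approximable for every $m\geq1$, and that $\ell_{m}=\ell(\Gamma_{m})\rightarrow\infty$. Put $A_{m}=A(\Gamma_{m})$. Let $E\in\R$ and $M=1+|E|+\|V\|_{\infty}$. Then $E$ is not an eigenvalue of $H_{V}$, provided that one of the following holds, with a constant $C_{*}<\infty$ depending only on $d$:
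\begin{enumerate}[(i)]
\item $\displaystyle\limsup_{m\rightarrow\infty}\frac{w_{m}}{A_{m}\ell_{m}^{d}}>C_{*}M^{d}$;
\item $d=2$ and $\displaystyle\limsup_{m\rightarrow\infty}\frac{w_{m}}{A_{m}\log^{2}A_{m}}>C_{*}M$.
\end{enumerate}
In particular, $H_{V}$ has no eigenvalues if $w_{m}/A_{m}^{2}\rightarrow\infty$, or if $d=2$ and $w_{m}/(A_{m}\log^{2}A_{m})\rightarrow\infty$.
\end{thm}

No smoothness or smallness of $V$ is required. The lattices may have any shape and need not be related to one another. Since \eqref{gor:approx} is preserved when $w$ is decreased, the approximation is only needed on a ball whose radius is polynomial in $A$.

Three applications follow. For a real number or a real matrix $\alpha$, let $\|\alpha\|_{\T}$ be the largest distance from an entry of $\alpha$ to $\Z$, and set
$$
\beta_{2}(\alpha)=\limsup_{q\rightarrow\infty}\frac{-\log\|q\alpha\|_{\T}}{q^{2}\log^{2}q},\qquad
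\beta_{d}(\alpha)=\limsup_{q\rightarrow\infty}\frac{-\log\|q\alpha\|_{\T}}{q^{2d}}\quad(d\geq3).
$$
The condition $\beta_{d}(\alpha)=\infty$ defines a dense $G_{\delta}$ set.

\begin{cor}\label{gor:cor}
The operator $H_{V}$ has purely continuous spectrum in each of the following cases.
\begin{enumerate}[(a)]
\item (Quasiperiodic potentials.) $V(x)=f(\theta+\alpha x)$, where $f:\T^{b}\rightarrow\R$ is H\"older continuous, $\theta\in\T^{b}=\R^{b}/\Z^{b}$, and $\alpha\in\R^{b\times d}$ satisfies $\beta_{d}(\alpha)=\infty$.
\item (Moir\'e potentials.) $V(x)=F(x,e^{i\vartheta}x+s)$ on $\R^{2}=\CC$. Here $F$ is real, H\"older continuous and $\Lambda$-periodic in each variable, $(\Lambda,\sigma)$ is either $(\Z[i],1)$ or $(\Z[e^{i\pi/3}],\sqrt{3})$, $s\in\CC$, and the twist angle $\vartheta\in(-\pi,\pi)$ satisfies $\beta_{2}(\sigma^{-1}\tan\frac{\vartheta}{2})=\infty$.
\item (Limit-periodic potentials.) $V=\sum_{n\geq0}V_{n}$, where $V_{n}$ is real and $2^{n}\Lambda$-periodic for a fixed lattice $\Lambda$, and $\|V_{n}\|_{\infty}\leq C\exp(-2^{\eta n})$, with $\eta>2$ if $d=2$ and $\eta>2d$ if $d\geq3$.
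\end{enumerate}
\end{cor}

Thomas' theorem and the Baire category argument of Simon \cite{Si95} already give continuous spectrum for a residual set of frequencies in (a), or of angles in (b). That argument gives no rate of approximation, and so it names no incommensurate example. In contrast, (b) applies to $\sigma^{-1}\tan\frac{\vartheta}{2}=\sum_{n}a_{n}^{-1}$, where $a_{1}=2$ and $a_{n+1}=2^{a_{n}^{3}}$, for all $F$ and $s$ at once. Potentials of the form (b) describe the photonic lattices in which Wang et al.\ \cite{WaEtAl20} observed localisation of light at incommensurate angles. The corollary shows that incommensurability alone cannot guarantee a square-integrable mode, at any depth of the potential.

For planar potentials as in (c), with $\eta$ large, Karpeshina and Lee \cite{KaLe13} proved that the absolutely continuous spectrum contains a half-line. Karpeshina -- Parnovski -- Shterenberg \cite{KaPaSh20} proved the same in every dimension for trigonometric polynomials with generic frequencies. These results concern high energies and do not exclude eigenvalues. Ours is complementary: it holds at all energies, but does not distinguish between absolutely and singular continuous spectrum. We do not claim that the rates in Theorem \ref{gor:theorem} are optimal.

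In place of the Cayley--Hamilton theorem we use a count of dimensions. The $\Gamma$-translates of an eigenfunction of $H_{V}$ supply about one approximate solution of the periodic equation per cell. The eigenfunction may decay very slowly, but a fixed proportion of the span of its translates can still be cut off with an exponentially small error (Lemma \ref{gor:cutoff}). The density of states of $H_{W}$ therefore gives mass $c/A$ to an interval of length $e^{-cw}$. This is incompatible with Lemma \ref{gor:periodic}, a log-H\"older estimate for periodic operators which depends on the lattice only through its shortest vector.

Log-H\"older continuity of the density of states, and the use of subharmonicity to prove it, go back to Craig -- Simon \cite{CrSi83}. Bourgain -- Klein \cite{BoKl13} proved a weaker logarithmic modulus of continuity for all bounded potentials on $\R^{2}$ and $\R^{3}$; their argument does not reach $d\geq4$. We borrow from them the idea of imposing linear conditions on a large space of approximate solutions and comparing the outcome with unique continuation. The iteration of the Poincar\'e and Caccioppoli inequalities in Lemma \ref{gor:cutoff} is in the spirit of Colding -- Minicozzi \cite{CoMi97} and Kleiner \cite{Kl10}. The planar rate (ii) relies on the work of Logunov -- Malinnikova -- Nadirashvili -- Nazarov \cite{LMNN20} on the Landis conjecture.

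Throughout, $c$ and $C$ are positive constants which depend only on $d$ and may change from line to line. We write $\|\cdot\|$ for the norm of $L^{2}(\R^{d})$ and $\|\cdot\|_{S}$ for that of $L^{2}(S)$. We often use the interior estimate: if $-\Delta u+Uu=0$ in $x+B_{2}$, then $\sup_{x+B_{1}}|u|$ is at most $\|u\|_{x+B_{2}}$ times a constant depending on $d$ and $\|U\|_{\infty}$.

\section{Density of states of periodic operators}

Part (i) of the theorem comes from comparing an upper and a lower bound on the density of states of the approximating operator. This section proves the upper bound, Lemma \ref{gor:periodic}, which holds for every bounded periodic potential. The lower bound, which presupposes an eigenfunction of $H_{V}$, is proved in Section \ref{gor:secproof}.

We recall the Floquet decomposition (see e.g.\ \cite[Section XIII.16]{ReSi78}). Let $W$ be real, bounded and $\Gamma$-periodic. Let $\Omega$ be the Voronoi cell of $\Gamma$ at the origin, and let $\Gamma^{*}=\{\xi:\xi\cdot\gamma\in2\pi\Z\text{ for all }\gamma\in\Gamma\}$. Then $H_{W}$ is unitarily equivalent to the direct integral, over $k\in\R^{d}/\Gamma^{*}$, of the operators
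$$
H_{W}(k)=(-i\nabla+k)^{2}+W\quad\text{on }L^{2}(\R^{d}/\Gamma).
$$
Each has discrete spectrum $\lambda_{1}(k)\leq\lambda_{2}(k)\leq\cdots$, and the range of $\lambda_{j}$ is the $j$-th band. The density of states of a bounded interval $I$ is
\begin{equation}\label{gor:dos}
N_{W}(I)=\frac{1}{A}\|\chi_{I}(H_{W})\chi_{\Omega}\|_{\mathrm{HS}}^{2}=\frac{1}{(2\pi)^{d}}\int_{\R^{d}/\Gamma^{*}}\#\{j:\lambda_{j}(k)\in I\}\,dk,
\end{equation}
where $\chi$ denotes an indicator function and HS the Hilbert--Schmidt norm.

\begin{lemma}\label{gor:periodic}
Let $W$ be real and $\Gamma$-periodic, with $\ell=\ell(\Gamma)\geq1$. Let $E\in\R$ and $M\geq1$ satisfy $\|W-E\|_{\infty}\leq M$. Then for every $0<\varepsilon<1$,
\begin{equation}\label{gor:logholder}
N_{W}([E-\varepsilon,E+\varepsilon])\leq\frac{C(M\ell)^{d}}{\log(1/\varepsilon)}.
\end{equation}
\end{lemma}

\begin{rmk}
A band contained in $I$ contributes $1/A$ to \eqref{gor:dos}. Hence every band which contains $E$ has length at least $\exp(-CM^{d}A\ell^{d})$. This is a quantitative form of Thomas' theorem.
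\end{rmk}

\begin{proof}[Proof of Lemma \ref{gor:periodic}]
Rotate the coordinates so that $\ell e_{1}\in\Gamma$, and put $U=W-E$ and $\tau=4M\ell\geq4$. Let $\nu(k)$ be the number of $j$ with $|\lambda_{j}(k)-E|\leq\varepsilon$. Fix $k\in\R^{d}$, and label the Fourier basis of $L^{2}(\R^{d}/\Gamma)$ by $\xi\in k+\Gamma^{*}$. For $z\in\CC$,
$$
L(z):=H_{W}(k+ze_{1})-E=p(z)+U,
$$
where $p(z)$ is diagonal with entries $p_{\xi}(z)=|\xi|^{2}+2z\xi_{1}+z^{2}$. Norms in this proof refer to $L^{2}(\R^{d}/\Gamma)$.

\emph{Reduction to a finite matrix.} Let $P$ be the projection onto the modes with $|\xi|\leq10\tau$, and let $Q=1-P$. For $|z|\leq3\tau$ and $|\xi|>10\tau$ we have $|p_{\xi}(z)|\geq|\xi|^{2}-6\tau|\xi|-9\tau^{2}\geq31\tau^{2}$. By the Neumann series, $QL(z)Q$ has an inverse $G(z)$ on the range of $Q$, which is analytic in a neighbourhood of the disc $|z|\leq3\tau$. On this disc,
$$
\|G(z)\|\leq\frac{1}{31\tau^{2}-M}\leq\frac{1}{4M}.
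$$
Consider the Schur complement, a finite matrix acting on the range of $P$:
$$
S(z)=Pp(z)P+PUP-PUQ\,G(z)\,QUP.
$$
The last two terms together have norm at most $2M$, and $|p_{\xi}(z)|\leq169\tau^{2}$ for $|\xi|\leq10\tau$. Thus $\|S(z)\|\leq170\tau^{2}$, and the subharmonic function
$$
h(z)=\log\Big|\det\frac{S(z)}{170\tau^{2}}\Big|
$$
satisfies $h\leq0$ for $|z|\leq3\tau$. (If $P=0$ we put $h=0$.)

\emph{Upper bound on the real axis.} Let $x\in[-\tau,\tau]$. Let $y$ belong to the spectral subspace of $L(x)$ for $[-\varepsilon,\varepsilon]$, and put $f=L(x)y$, so that $\|f\|\leq\varepsilon\|y\|$. Solving the $Q$-component of $L(x)y=f$ and substituting the result in the $P$-component gives
$$
Qy=G(x)(Qf-QUPy),\qquad S(x)Py=Pf-PUQ\,G(x)\,Qf.
$$
By the first identity $\|Qy\|\leq\frac{1}{2}\|y\|$, whence $\|y\|\leq2\|Py\|$. By the second, $\|S(x)Py\|\leq3\varepsilon\|Py\|$. The vectors $Py$ form a space of dimension $\nu(k+xe_{1})$. So $S(x)/(170\tau^{2})$ has at least this many singular values not exceeding $\varepsilon$, and the others do not exceed $1$. Therefore
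\begin{equation}\label{gor:real}
h(x)\leq-\nu(k+xe_{1})\log(1/\varepsilon).
\end{equation}

\emph{Lower bound at one complex point.} We use the complex quasimomentum of Thomas \cite{Th73}. Since $\ell e_{1}\in\Gamma$, every $\xi\in k+\Gamma^{*}$ has $\xi_{1}\in k_{1}+\frac{2\pi}{\ell}\Z$. Choose a real $x_{0}$ with $|x_{0}|\leq\pi/\ell$ and $k_{1}+x_{0}\in\frac{\pi}{\ell}+\frac{2\pi}{\ell}\Z$, and let $z_{0}=x_{0}+i\tau$. Then $|\xi_{1}+x_{0}|\geq\pi/\ell$, and hence also $|\xi_{1}|\leq2|\xi_{1}+x_{0}|$. Consequently
$$
|p_{\xi}(z_{0})|\geq|\operatorname{Im}p_{\xi}(z_{0})|=2\tau|\xi_{1}+x_{0}|\geq\max(4M,\tau|\xi_{1}|).
$$
It follows that $S(z_{0})=Pp(z_{0})P\,(1+K)$ with $\|K\|\leq\frac{1}{2}$. Each eigenvalue of $1+K$ has modulus at least $\frac{1}{2}$, so
\begin{equation}\label{gor:complex}
h(z_{0})\geq-\sum_{\xi\in k+\Gamma^{*},\,|\xi|\leq10\tau}\log\frac{340\tau}{|\xi_{1}|}.
\end{equation}

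\emph{Comparison of the two bounds.} Let $\omega$ be the harmonic measure of the half-disc $\{|z|<3\tau,\ \operatorname{Im}z>0\}$ seen from $z_{0}$. The point $z_{0}/\tau$ lies in the fixed compact segment $[-1,1]+i$. By scaling, $\omega\geq c\tau^{-1}dx$ on $[-\tau,\tau]$. As $h$ is subharmonic and non-positive,
$$
h(z_{0})\leq\int h\,d\omega\leq\frac{c}{\tau}\int_{-\tau}^{\tau}h(x)\,dx.
$$
Together with \eqref{gor:real} and \eqref{gor:complex}, this gives
$$
\log(1/\varepsilon)\cdot\frac{1}{2\tau}\int_{-\tau}^{\tau}\nu(k+xe_{1})\,dx\leq C\sum_{\xi\in k+\Gamma^{*},\,|\xi|\leq10\tau}\log\frac{340\tau}{|\xi_{1}|}.
$$
Integrate over $k\in\R^{d}/\Gamma^{*}$. On the left we use \eqref{gor:dos} and the translation invariance of $dk$, and on the right we unfold the sum:
$$
\log(1/\varepsilon)\,N_{W}([E-\varepsilon,E+\varepsilon])\leq C\int_{|\xi|\leq10\tau}\log\frac{340\tau}{|\xi_{1}|}\,d\xi\leq C\tau^{d}.
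$$
This is \eqref{gor:logholder}.
\end{proof}

\section{Proof of the theorem}\label{gor:secproof}

Lemma \ref{gor:translates}, below, turns one eigenfunction of $H_{V}$ into a large space of approximate solutions of the periodic equation. Lemma \ref{gor:cutoff} turns that space into a lower bound on the density of states.

We first record a geometric fact. If $\ell\geq1$, then all the successive minima of $\Gamma$ are at least $1$, and by Minkowski's second theorem their product is at most $CA$. So $\Gamma$ contains $d$ independent vectors of length at most $CA$, and there is $\kappa=\kappa(d)$ such that $B_{\ell/2}\subset\Omega\subset B_{\kappa A}$. Comparing volumes,
\begin{equation}\label{gor:count}
\frac{|B_{r/2}|}{A}\leq\#(\Gamma\cap B_{r})\leq\frac{|B_{2r}|}{A},\qquad r\geq2\kappa A.
\end{equation}

\begin{lemma}\label{gor:translates}
Suppose that $E$ is an eigenvalue of $H_{V}$. There are $c_{0}=c_{0}(d)>0$ and $\ell_{0}=\ell_{0}(V,E)\geq1$ with the following property. Let $W$ be $\Gamma$-periodic and satisfy \eqref{gor:approx}, with $\ell,w\geq\ell_{0}$, and let $2\kappa A\leq r\leq w^{2}/2$. Then there is a finite-dimensional space $\cU$ of real functions in $H^{2}(\R^{d})$ such that $\dim\cU\geq c_{0}r^{d}/A$ and
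\begin{equation}\label{gor:space}
\|u\|\leq2\|u\|_{B_{2r}},\qquad\|(H_{W}-E)u\|_{B_{w^{2}/2}}\leq e^{-w/2}\|u\|,\qquad\forall u\in\cU.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi$ be a real eigenfunction with $\|\psi\|=1$. It is bounded, by the interior estimate. Write $\psi=\psi_{0}+\psi_{1}$ with $\psi_{0}=\psi\chi_{B_{\ell/2}}$. If $\ell_{0}$ is large then $\|\psi_{1}\|\leq\frac{1}{10}$. Let $n=\#(\Gamma\cap B_{r})$, and for $a=(a_{\gamma})\in\R^{n}$ define
$$
T_{i}a=\sum_{\gamma\in\Gamma\cap B_{r}}a_{\gamma}\psi_{i}(\cdot-\gamma)\quad(i=0,1),\qquad u_{a}=T_{0}a+T_{1}a.
$$
The translates of $\psi_{0}$ live on disjoint subsets of $B_{2r}$, so $\frac{9}{10}|a|\leq\|T_{0}a\|_{B_{2r}}=\|T_{0}a\|\leq|a|$. Since $\|T_{1}\|_{\mathrm{HS}}^{2}\leq n/100$, at most $n/4$ singular values of $T_{1}$ exceed $\frac{1}{5}$. Thus there is a subspace of $\R^{n}$ of dimension at least $3n/4$ on which $\|T_{1}a\|\leq\frac{1}{5}|a|$. On this subspace,
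$$
\|u_{a}\|_{B_{2r}}\geq\tfrac{7}{10}|a|,\qquad\|u_{a}\|\leq\tfrac{6}{5}|a|.
$$
Let $\cU$ be its image under $a\mapsto u_{a}$. The first inequality in \eqref{gor:space} follows, and so does the bound on the dimension, by \eqref{gor:count}.

As $W$ is $\Gamma$-periodic, $(H_{W}-E)[\psi(\cdot-\gamma)]=[(W-V)\psi](\cdot-\gamma)$. For $|\gamma|\leq w^{2}/2$, the norm of this function on $B_{w^{2}/2}$ is at most $\|\psi\|_{\infty}e^{-w}$, by \eqref{gor:approx}. Hence
$$
\|(H_{W}-E)u_{a}\|_{B_{w^{2}/2}}\leq\sqrt{n}\,|a|\,\|\psi\|_{\infty}e^{-w}\leq Cw^{d}\|\psi\|_{\infty}e^{-w}\|u_{a}\|,
$$
which gives the second inequality in \eqref{gor:space} when $\ell_{0}$ is large.
\end{proof}

An element of $\cU$ need not be small near any given sphere, so a direct cut-off could destroy the exponential accuracy in \eqref{gor:space}. We force decay by linear conditions in a shell of thickness of order $w$. The number of conditions grows like $r^{d-1}$, whereas $\dim\cU$ grows like $r^{d}$.

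\begin{lemma}\label{gor:cutoff}
There is $C_{1}=C_{1}(d)$ such that the following holds for $M\geq1$ and $w\geq w_{0}(d,M)$. Let $W$ be real and $\Gamma$-periodic, with $\ell\geq1$ and $\|W-E\|_{\infty}\leq M-1$. Put $r=C_{1}M^{d/2}Aw$, and assume that $4r\leq w^{2}/2$. If a space $\cU$ of real functions in $H^{2}(\R^{d})$ satisfies \eqref{gor:space} and $\dim\cU\geq c_{0}r^{d}/A$, then
\begin{equation}\label{gor:lower}
N_{W}([E-e^{-w/4},E+e^{-w/4}])\geq\frac{c}{A}.
\end{equation}
\end{lemma}

\begin{proof}
Since $A\geq|B_{1/2}|$, we may take $C_{1}$ so large that $r\geq\max(w+2,2\kappa A)$. For $0<t\leq w+2$ consider the shells
$$
\Sigma_{t}=\{x:||x|-3r|<t\}\subset B_{4r}.
$$
Tile $\R^{d}$ by cubes of side $\delta=(10\sqrt{dM})^{-1}$. Let $\cU_{0}$ consist of those $u\in\cU$ which have mean zero on every cube meeting $\Sigma_{w}$. There are at most $CM^{d/2}r^{d-1}w=CC_{1}^{-1}r^{d}/A$ such cubes, so for large $C_{1}$,
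\begin{equation}\label{gor:dim}
\dim\cU_{0}\geq\frac{c_{0}r^{d}}{2A}.
\end{equation}

Let $u\in\cU_{0}$ with $\|u\|=1$, and put $f=(H_{W}-E)u$ and $J(t)=\|u\|_{\Sigma_{t}}^{2}$. By \eqref{gor:space}, $\|f\|_{B_{4r}}^{2}\leq e^{-w}$. For $0\leq t\leq w$, let $0\leq\zeta\leq1$ be a $1$-Lipschitz function equal to $1$ on $\Sigma_{t+1}$ and to $0$ outside $\Sigma_{t+2}$. Integration by parts gives
$$
\int\zeta^{2}|\nabla u|^{2}=\int\zeta^{2}u\,\big(f-(W-E)u\big)-2\int\zeta u\,\nabla\zeta\cdot\nabla u.
$$
Using $|uf|\leq\frac{1}{2}(u^{2}+f^{2})$ and $2|\zeta u\nabla\zeta\cdot\nabla u|\leq\frac{1}{2}\zeta^{2}|\nabla u|^{2}+2u^{2}|\nabla\zeta|^{2}$, we obtain the Caccioppoli inequality
\begin{equation}\label{gor:cacc}
\|\nabla u\|_{\Sigma_{t+1}}^{2}\leq5MJ(t+2)+e^{-w}.
\end{equation}
For $0<t\leq w$, the cubes meeting $\Sigma_{t}$ are contained in $\Sigma_{t+1}$, and $u$ has mean zero on each of them. The Poincar\'e inequality on these cubes and \eqref{gor:cacc} yield
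$$
J(t)\leq\frac{\delta^{2}}{\pi^{2}}\|\nabla u\|_{\Sigma_{t+1}}^{2}\leq e^{-4}J(t+2)+e^{-w}.
$$
Apply this with $t=2,4,\dots,2\lfloor w/2\rfloor$. Since $J\leq1$, for $w\geq4$ we get
$$
J(2)\leq e^{-4\lfloor w/2\rfloor}+2e^{-w}\leq3e^{-w}.
$$
Then \eqref{gor:cacc} with $t=0$ gives $\|\nabla u\|_{\Sigma_{1}}^{2}\leq16Me^{-w}$.

Now fix a smooth function $0\leq\phi\leq1$, equal to $1$ on $B_{3r-1}$ and to $0$ outside $B_{3r+1}$, whose first and second derivatives are bounded by $C$. For $v=\phi u$ we have $\|v\|\geq\|u\|_{B_{2r}}\geq\frac{1}{2}$ and
$$
(H_{W}-E)v=\phi f-2\nabla\phi\cdot\nabla u-u\Delta\phi.
$$
The last two terms vanish outside $\Sigma_{1}$. Thus, for $w\geq w_{0}(d,M)$,
\begin{equation}\label{gor:quasi}
\|(H_{W}-E)v\|\leq C\sqrt{M}e^{-w/2}\|v\|\leq\tfrac{1}{2}e^{-w/4}\|v\|.
\end{equation}

The map $u\mapsto\phi u$ is injective on $\cU_{0}$. Let $(v_{i})$ be an orthonormal basis of its image, and let $I$ be the interval in \eqref{gor:lower}. By \eqref{gor:quasi} and the spectral theorem, $\|\chi_{I}(H_{W})v_{i}\|^{2}\geq\frac{3}{4}$. The $v_{i}$ are supported in $B_{4r}$, and the cells $\gamma+\Omega$ which meet $B_{4r}$ lie in $B_{5r}$. By periodicity and \eqref{gor:dos},
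$$
\tfrac{3}{4}\dim\cU_{0}\leq\|\chi_{I}(H_{W})\chi_{B_{4r}}\|_{\mathrm{HS}}^{2}\leq|B_{5r}|\,N_{W}(I).
$$
Together with \eqref{gor:dim}, this proves \eqref{gor:lower}.
\end{proof}

In the plane we can bound the dimension of $\cU$ directly. The next lemma does not involve periodicity, and is proved in Section \ref{gor:secplanar}.

\begin{lemma}\label{gor:planar}
There are absolute constants $C_{2},\rho_{0}<\infty$ with the following property. Let $U:\R^{2}\rightarrow[-\frac{1}{3},\frac{1}{3}]$ be measurable and let $\rho\geq\rho_{0}$. Let $\cV$ be a finite-dimensional space of real functions in $H^{2}(\R^{2})$ such that
\begin{equation}\label{gor:planarhyp}
\|u\|\leq2\|u\|_{B_{\rho}},\qquad\|(-\Delta+U)u\|_{B_{3\rho}}\leq\exp(-C_{2}\rho\log^{3/2}\rho)\|u\|,\qquad\forall u\in\cV.
\end{equation}
Then $\dim\cV\leq C_{2}\rho\log^{1/2}\rho$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{gor:theorem}]
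Suppose that $E$ is an eigenvalue. We show that the upper limit in (i) is at most $CM^{d}$ and, if $d=2$, that the one in (ii) is at most $CM$. In each case we may assume that the upper limit is positive, and pass to a subsequence along which it is attained. We suppress the index $m$, which is taken large. Note that $\ell$, $A$ and $w$ all tend to infinity, and that $\|W-E\|_{\infty}\leq M-1$.

(i) Let $r=C_{1}M^{d/2}Aw$. Since $w/(A\ell^{d})$ stays away from zero and $\ell\rightarrow\infty$, we have $w/A\rightarrow\infty$. So eventually $2\kappa A\leq r\leq w^{2}/8$, and Lemmas \ref{gor:translates} and \ref{gor:cutoff} apply. Combining \eqref{gor:lower} with Lemma \ref{gor:periodic},
$$
\frac{c}{A}\leq N_{W}([E-e^{-w/4},E+e^{-w/4}])\leq\frac{C(M\ell)^{d}}{w}.
$$
Hence $w\leq CM^{d}A\ell^{d}$.

(ii) Let $a=\sqrt{3M}$, and put
$$
r=C_{3}\,aA\log^{1/2}A,\qquad\rho=2ar,\qquad C_{3}=4C_{2}/c_{0}.
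$$
Since $w/(A\log^{2}A)$ stays away from zero, eventually $2\kappa A\leq r\leq w^{2}/12$. Also $\rho\geq\rho_{0}$ and $\log\rho\leq2\log A$ for large $m$. Let $\cU$ be given by Lemma \ref{gor:translates}, and rescale:
$$
\cV=\{u(\cdot/a):u\in\cU\},\qquad U(y)=a^{-2}(W(y/a)-E).
$$
Then $|U|\leq\frac{1}{3}$. By \eqref{gor:space}, every $v\in\cV$ satisfies $\|v\|\leq2\|v\|_{B_{\rho}}$ and $\|(-\Delta+U)v\|_{B_{3\rho}}\leq e^{-w/2}\|v\|$. On the other hand,
$$
\dim\cV\geq\frac{c_{0}r^{2}}{A}=2C_{2}\rho\log^{1/2}A>C_{2}\rho\log^{1/2}\rho.
$$
By Lemma \ref{gor:planar}, the second condition in \eqref{gor:planarhyp} must fail for $\cV$. This forces
$$
w<2C_{2}\rho\log^{3/2}\rho\leq CMA\log^{2}A.
$$

The last assertion of the theorem follows because $A\ell^{d}\leq CA^{2}$.
\end{proof}

\begin{rmk}
For $d=2,3$ one could use the estimate of Bourgain -- Klein \cite{BoKl13} in the proof of (i), in place of Lemma \ref{gor:periodic}. Their modulus of continuity is $\log^{-1/4}(1/\varepsilon)$ for $d=2$ and $\log^{-1/8}(1/\varepsilon)$ for $d=3$, which would require $w/A^{4}\rightarrow\infty$ and $w/A^{8}\rightarrow\infty$, respectively.
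\end{rmk}

\begin{proof}[Proof of Corollary \ref{gor:cor}]
In this proof constants may depend on the potential. In (a) and (b) we may assume that $\|q\alpha\|_{\T}$ never vanishes, since otherwise $V$ is periodic and is approximable with arbitrarily large $w$.

(a) Let $\mu$ be the H\"older exponent of $f$. Take a sequence $q\rightarrow\infty$ realising $\beta_{d}(\alpha)=\infty$, and let $p$ be an integer matrix nearest to $q\alpha$. The potential $W(x)=f(\theta+q^{-1}px)$ is $q\Z^{d}$-periodic, so $\ell=q$ and $A=q^{d}$. Moreover $|V(x)-W(x)|\leq C(|x|\,\|q\alpha\|_{\T})^{\mu}$. With $w=-\frac{\mu}{2}\log\|q\alpha\|_{\T}$ we get
$$
\|V-W\|_{B_{w^{2}}}\leq Cw^{d+2\mu}e^{-2w}\leq e^{-w}
$$
for large $q$. The upper limit in (ii) is infinite if $d=2$, and the one in (i) is infinite if $d\geq3$.

(b) Let $\alpha=\sigma^{-1}\tan\frac{\vartheta}{2}$, and choose $q$, $p$ and $w$ as in (a). The lattice $\Lambda$ is a ring which contains $g=q+i\sigma p$ and $\bar{g}$. The angle $\vartheta'=2\arctan(\sigma p/q)$ satisfies $e^{i\vartheta'}=g/\bar{g}$ and $|\vartheta-\vartheta'|\leq2\sigma\|q\alpha\|_{\T}$. Put $\Gamma=\bar{g}\Lambda$. Both $\Gamma$ and $e^{i\vartheta'}\Gamma=g\Lambda$ are contained in $\Lambda$, so $W(x)=F(x,e^{i\vartheta'}x+s)$ is $\Gamma$-periodic. We have $\ell=|g|\geq q$ and $A\leq|g|^{2}\leq Cq^{2}$. The error is estimated as in (a), and (ii) applies at every energy.

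(c) Take $\Gamma=2^{m}\Lambda$, $W=\sum_{n\leq m}V_{n}$ and $w=2^{\eta m}$. Then $\|V-W\|_{\infty}\leq Ce^{-4w}$, which gives \eqref{gor:approx} for large $m$. Finally $A\ell^{d}\leq C2^{2dm}$, and $A\log^{2}A\leq Cm^{2}2^{2m}$ if $d=2$.
\end{proof}

\section{Proof of Lemma \ref{gor:planar}}\label{gor:secplanar}

We correct the elements of $\cV$ to exact solutions, and then count exact solutions by their order of vanishing at the origin. Both steps use the following local form of the planar Landis theorem. It is essential here that the potential is real.

\begin{prop}[{\cite[Section 2]{LMNN20}}]\label{gor:landis}
There is an absolute constant $C$ with the following property. Let $R>2$, and let $u$ be a real solution of $-\Delta u+Uu=0$ in $B_{R}\subset\R^{2}$, where $U$ is real and $|U|\leq1$. If $\sup_{B_{R}}|u|\leq e^{N}\sup_{B_{R/2}}|u|$, then
$$
\sup_{B_{t}}|u|\geq\Big(\frac{t}{R}\Big)^{C(R\log^{1/2}R+N)}\sup_{B_{R}}|u|,\qquad0<t<\frac{R}{4}.
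$$
\end{prop}

The correction requires a right inverse of $-\Delta+U$ on a large disc. The Dirichlet problem may be resonant, so we first move its eigenvalues by changing the potential outside the disc.

\begin{claim}\label{gor:inverse}
Let $U:\R^{2}\rightarrow[-\frac{1}{3},\frac{1}{3}]$ be measurable, and let $R$ exceed an absolute constant. There is a linear map $\mathcal{G}:L^{2}(B_{R})\rightarrow H^{2}(B_{R})$, preserving real functions, such that
$$
(-\Delta+U)\mathcal{G}f=f\ \text{ in }B_{R},\qquad\|\mathcal{G}f\|_{B_{R}}\leq\exp(CR\log^{3/2}R)\|f\|_{B_{R}}.
$$
\end{claim}

\begin{proof}
Let $D=B_{9R}\setminus B_{R}$. For $0\leq s\leq\frac{1}{3}$, consider $L_{s}=-\Delta+U+s\chi_{D}$ on $B_{9R}$ with Dirichlet boundary conditions. We first show that every eigenfunction $\varphi$ of $L_{s}$ whose eigenvalue satisfies $|\lambda|\leq\frac{1}{3}$ obeys
\begin{equation}\label{gor:mass}
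\|\varphi\|_{D}^{2}\geq m_{R}\|\varphi\|_{B_{9R}}^{2},\qquad m_{R}=\exp(-CR\log^{3/2}R).
\end{equation}
It suffices to treat real $\varphi$ with $\|\varphi\|_{B_{9R}}=1$ and $\|\varphi\|_{B_{R}}^{2}\geq\frac{1}{2}$. Then $\sup_{B_{R}}|\varphi|\geq c/R$, while $\sup_{B_{8R}}|\varphi|\leq C$ by the interior estimate. Fix a point $x_{0}$ with $|x_{0}|=2R$, so that
$$
B_{R}\subset x_{0}+B_{3R},\qquad x_{0}+B_{6R}\subset B_{8R}.
$$
The potential $U+s\chi_{D}-\lambda$ is bounded by $1$ in absolute value. So Proposition \ref{gor:landis} applies in $x_{0}+B_{6R}$, with $N=\log(CR)$ and $t=1$, and gives $\sup_{x_{0}+B_{1}}|\varphi|\geq\exp(-CR\log^{3/2}R)$. Since $x_{0}+B_{2}\subset D$, the interior estimate now yields \eqref{gor:mass}.

Let $\mu_{1}(s)\leq\mu_{2}(s)\leq\cdots$ be the eigenvalues of $L_{s}$. By analytic perturbation theory \cite[Chapter XII]{ReSi78}, each $\mu_{j}$ is continuous and piecewise analytic, and away from finitely many points $\mu_{j}'(s)=\|\varphi\|_{D}^{2}$ for a corresponding normalised eigenfunction $\varphi$. Thus $\mu_{j}$ is non-decreasing, and by \eqref{gor:mass} we have $\mu_{j}'\geq m_{R}$ wherever $|\mu_{j}|\leq\frac{1}{3}$. For $0<\epsilon\leq\frac{1}{3}$, the set $\{s:|\mu_{j}(s)|\leq\epsilon\}$ is therefore an interval of length at most $2\epsilon/m_{R}$.

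This interval is empty unless the $j$-th Dirichlet eigenvalue of $-\Delta$ on $B_{9R}$ is at most $\frac{2}{3}$, which happens for at most $CR^{2}$ values of $j$. Take $\epsilon=cm_{R}R^{-2}$ with $c$ small. Then the intervals do not cover $[0,\frac{1}{3}]$, so $\|L_{s}^{-1}\|\leq\epsilon^{-1}$ for some $s$. Extend $f$ by zero, and let $\mathcal{G}f$ be the restriction of $L_{s}^{-1}f$ to $B_{R}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gor:planar}]
Apply Claim \ref{gor:inverse} with $R=3\rho$. For $u\in\cV$, define on $B_{3\rho}$ the function
$$
\tilde{u}=u-\mathcal{G}(-\Delta+U)u,
$$
which is a real solution of $-\Delta\tilde{u}+U\tilde{u}=0$. If $C_{2}$ is large, then \eqref{gor:planarhyp} gives $\|\tilde{u}-u\|_{B_{3\rho}}\leq\frac{1}{4}\|u\|$, and hence
$$
\|\tilde{u}\|_{B_{\rho}}\geq\tfrac{1}{4}\|u\|,\qquad\|\tilde{u}\|_{B_{3\rho}}\leq\tfrac{5}{4}\|u\|.
$$
In particular the linear map $u\mapsto\tilde{u}$ is injective. Denote its image by $\mathcal{W}$. By the interior estimate, every $v\in\mathcal{W}$ satisfies $\sup_{B_{2\rho}}|v|\leq C\rho\sup_{B_{\rho}}|v|$. Proposition \ref{gor:landis} with $R=2\rho$ then shows that, for some $K\leq C\rho\log^{1/2}\rho$ independent of $v$,
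\begin{equation}\label{gor:order}
\liminf_{t\rightarrow0}\,t^{-K}\sup_{B_{t}}|v|>0,\qquad\forall v\in\mathcal{W}\setminus\{0\}.
\end{equation}

For integers $j\geq0$ let $\mathcal{W}_{j}=\{v\in\mathcal{W}:v(x)=O(|x|^{j})\text{ as }x\rightarrow0\}$. Then $\mathcal{W}_{0}=\mathcal{W}$, and $\mathcal{W}_{j}=\{0\}$ for $j>K$ by \eqref{gor:order}. It remains to show that
\begin{equation}\label{gor:two}
\dim(\mathcal{W}_{j}/\mathcal{W}_{j+1})\leq2,
\end{equation}
for then $\dim\cV\leq2(K+1)\leq C_{2}\rho\log^{1/2}\rho$, provided $C_{2}$ is large.

The bound \eqref{gor:two} is classical (Hartman -- Wintner \cite{HaWi53}); here is the argument for a bounded measurable potential. Let $v\in\mathcal{W}_{j}$, so that $\Delta v=Uv=O(|x|^{j})$. Identify $\R^{2}$ with $\CC$ and put
$$
g(x)=\frac{1}{2\pi}\int_{B_{1}}\bigg(\log\Big|1-\frac{x}{y}\Big|+\operatorname{Re}\sum_{n=1}^{j}\frac{x^{n}}{ny^{n}}\bigg)\Delta v(y)\,dy,
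$$
where $dy$ is area measure. This differs from the Newtonian potential of $\chi_{B_{1}}\Delta v$ by a harmonic polynomial, so $v-g$ is harmonic in $B_{1}$. For $|y|\geq2|x|$ the bracket is $O(|x/y|^{j+1})$, and this region contributes $O(|x|^{j+1})$ to the integral. The region $|y|<2|x|$ contributes $O(|x|^{j+2})$, by scaling. Thus $g=O(|x|^{j+1})$, and the harmonic function $v-g$ is $O(|x|^{j})$. Consequently
$$
v(x)=\operatorname{Re}(b\,x^{j})+O(|x|^{j+1})\qquad\text{for some }b\in\CC.
$$
The map sending $v$ to its leading term $\operatorname{Re}(b\,x^{j})$ is linear, its kernel is $\mathcal{W}_{j+1}$, and its range has real dimension at most $2$. This proves \eqref{gor:two}.
\end{proof}

\end{document}
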